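# The Cayley graph of Thompson's group $F$: density at least $18/5$ and the exact growth rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two results about the Cayley graph of Thompson's group $F$ in the generators $x_0,x_1$. First, its density is at least $3.6$; the best previous lower bound was $3.50074\ldots$. Second, its growth rate is exactly $(3+\sqrt5)/2$, as conjectured by Elder, Fusy and Rechnitzer. The sphere of radius $n$ has size asymptotic to a constant times the $n$th power of this number. Neither proof uses a computer.

## 1. Introduction

Thompson's group is
$$F=\langle x_0,x_1,x_2,\ldots\mid x_jx_i=x_ix_{j+1}\ (i<j)\rangle ;$$
see [3]. It is generated by $x_0,x_1$, since $x_j=x_0^{-(j-1)}x_1x_0^{j-1}$ for $j\ge1$. Guba [5] proved lower bounds for two invariants of the corresponding Cayley graph, its density and its growth rate.

### Density

For a finite generating set $X$, put
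$$\operatorname{dens}(X)=\sup_Y\frac2{|Y|}\sum_{s\in X}|Y\cap sY|,$$
where $Y$ ranges over the nonempty finite subsets of $F$. This is the supremum of the average degrees of finite subgraphs of the Cayley graph. (The left and right Cayley graphs are isomorphic by inversion.) The edge-isoperimetric, or Cheeger, constant is $2|X|-\operatorname{dens}(X)$.

The successive lower bounds for $\operatorname{dens}\{x_0,x_1\}$ are as follows.

| Bound | Source |
|---|---|
| $3$ | Guba [5] |
| $3.5$ | Belk and Brown [1, 2] |
| $3.5004$ | Guba [7] |
| $3.50074529$ | Prellberg [10] |

The last two come from deleting vertices of low degree from the Belk–Brown sets. Guba also proved that $\operatorname{dens}\{x_0,x_1,x_2\}>5$ [7] and $\operatorname{dens}\{x_1,\bar x_1\}>3$ [6], where $\bar x_1=x_1x_0^{-1}$. In the other direction, OpenAI's proof that $F$ is nonamenable (see [8]) gives $\operatorname{dens}\{x_0,x_1\}<4$.

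**Theorem 1.** *We have*
$$\operatorname{dens}\{x_0,x_1\}\ge \frac{18}5 .$$
*Equivalently, the Cheeger constant of $F$ in these generators is at most $2/5$. More generally, $\operatorname{dens}\{x_0,\dots,x_m\}\ge 2+8m/5$ for all $m\ge1$, and $\operatorname{dens}\{x_1,\bar x_1\}\ge16/5$.*

We do not claim that $18/5$ is the exact density.

### Growth

Let $|g|$ be word length in $x_0^{\pm1},x_1^{\pm1}$, and let $s_n$ be the number of elements of length $n$. Guba [5] proved $\lim s_n^{1/n}\ge(3+\sqrt5)/2=2.61803\ldots$. Elder, Fusy and Rechnitzer [4] computed $s_n$ for $n\le1500$ and obtained the upper bound $2.62167\ldots$. They conjectured that Guba's bound is the true value. We prove this in a stronger form.

**Theorem 2.** *There are constants $C>0$ and $0<\lambda<(3+\sqrt5)/2$ such that*
$$s_n=C\left(\frac{3+\sqrt5}2\right)^n+O(\lambda^n).$$

Section 2 proves Theorem 1. Sections 3 and 4, which are independent of it, prove Theorem 2. We quote only the normal form for $F$, the Belk–Brown marked forest model, and Guba's length formula, each stated where it is used.

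Throughout, $\mathbb N=\{0,1,2,\dots\}$ and $u^+=\max(u,0)$. The symbol $[Q]$ is $1$ if the statement $Q$ holds and $0$ otherwise.

## 2. Proof of Theorem 1

The Belk–Brown construction rests on the scalar recursion $\Phi\mapsto z+\Phi^2$. Started at $0$, it reaches $1$ only if $z>1/4$, and this threshold produces the density $4-2\cdot\frac14$. We replace the scalars by matrices and lower the threshold to $1/5$. Lowering a threshold by coupling recursions is reminiscent of spatial coupling in coding theory [9], though we use no result from there.

### 2.1. Marked forests

A *tree* is either the trivial tree $\bullet$, of height $0$, or an ordered pair $T\wedge T'$ of trees, of height $1+\max(\operatorname{ht}T,\operatorname{ht}T')$. To *split* $T\wedge T'$ is to replace it by the two consecutive trees $T,T'$. A *marked forest* is a tuple $(T_1,\dots,T_\ell;i)$ with $1\le i\le\ell$.

We use the following fact ([2]; see [7, §2] for these conventions). For each fixed number of leaves, the marked forests with that many leaves embed injectively in $F$ in such a way that:

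- left multiplication by $x_0^{-1}$ replaces $i$ by $i-1$, if $i\ge2$;
- left multiplication by $x_1^{-1}$ splits $T_i$ and keeps the index $i$, if $T_i\ne\bullet$.

It follows that, for $j\ge1$, the element $x_j^{-1}$ splits $T_{i+j-1}$ and keeps the index $i$, provided that this tree exists and is nontrivial. Likewise, if $T_i\ne\bullet$, then $\bar x_1^{-1}$ splits $T_i$ and replaces $i$ by $i+1$.

Whenever one of these rules applies to $s^{-1}$ and a marked forest $v$, we call $(v,s^{-1}v)$ an *$s$-edge*.

### 2.2. A matrix criterion

Inequalities and minima of matrices are entrywise, while products and powers are matrix products. For a $d\times d$ matrix $M$, write
$$\langle M\rangle=\frac1d\sum_{i,j}M(i,j).$$

Let $P$ be a symmetric stochastic $d\times d$ matrix, and let $A$ be a nonnegative $d\times d$ matrix. Define
$$B_{-1}=0,\qquad B_{r+1}=\min(P,\;A+B_r^2)\quad(r\ge-1).$$
By induction this sequence is nondecreasing, and it is bounded by $P$. Call $(P,A)$ *admissible* if $B_r\to P$.

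**Lemma 3.** *If $(P,A)$ is admissible, there are nonnegative matrices $M_T$, indexed by trees, such that*
$$M_\bullet\le A,\qquad M_{T\wedge T'}\le M_TM_{T'},\qquad \sum_TM_T=P.$$

*Proof.* We construct $M_T$ by induction on height so that $\sum_{\operatorname{ht}T\le r}M_T=B_r$ for every $r$. Put $M_\bullet=B_0=\min(P,A)$.

Suppose the construction is complete through height $r$. Then
$$\sum_{\operatorname{ht}(T\wedge T')=r+1}M_TM_{T'}=B_r^2-B_{r-1}^2 .$$
The function $u\mapsto\min(p,a+u)$ is nondecreasing and $1$-Lipschitz, so
$$0\le B_{r+1}-B_r\le B_r^2-B_{r-1}^2 .$$
Choose $\theta_r(i,j)\in[0,1]$ with
$$(B_{r+1}-B_r)(i,j)=\theta_r(i,j)\,(B_r^2-B_{r-1}^2)(i,j).$$
For each tree $T\wedge T'$ of height $r+1$, set
$$M_{T\wedge T'}(i,j)=\theta_r(i,j)\,(M_TM_{T'})(i,j).$$
This completes the induction. Letting $r\to\infty$ gives $\sum_TM_T=P$. ∎

**Proposition 4.** *If $(P,A)$ is admissible and $\varepsilon=\langle A\rangle$, then*
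$$\operatorname{dens}\{x_0,\dots,x_m\}\ge2+2m(1-\varepsilon),\qquad \operatorname{dens}\{x_1,\bar x_1\}\ge4(1-\varepsilon).$$

*Proof.* Fix a large integer $L$, and give each marked forest the weight
$$w(T_1,\dots,T_\ell;i)=\begin{cases}\langle M_{T_1}\cdots M_{T_\ell}\rangle,&\ell\le L,\\0,&\ell>L.\end{cases}$$
For each pair $(\ell,i)$ with $1\le i\le\ell\le L$, the total weight is $\langle P^\ell\rangle=1$. Hence $\sum_vw(v)=\binom{L+1}2$.

Fix such a pair and an index $p\le\ell$. Since $P$ is doubly stochastic, the forests with $T_p=\bullet$ have total weight
$$\langle P^{p-1}M_\bullet P^{\ell-p}\rangle=\langle M_\bullet\rangle\le\varepsilon. \tag{1}$$

Let $W_s$ be the sum of $\min(w(v),w(v'))$ over all $s$-edges $(v,v')$. The weight does not depend on the marker, so
$$W_{x_0}=\binom L2 .$$
By Lemma 3, splitting a tree does not decrease the weight of a forest with $\ell<L$ trees. For $j\ge1$, there are $\binom{L-j+1}2$ pairs $(\ell,i)$ with $i\ge1$ and $i+j-1\le\ell<L$. Thus (1) gives
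$$W_{x_j}\ge(1-\varepsilon)\binom{L-j+1}2,\qquad W_{\bar x_1}\ge(1-\varepsilon)\binom L2 .$$

We pass from weights to sets by the standard level-set argument. Let $X$ be one of the generating sets in the statement. For $\tau>0$, the set $Y_\tau=\{v:w(v)>\tau\}$ is finite, because $w$ is summable. Partition it according to the number of leaves. Each part embeds in $F$, and no edge joins two different parts. Therefore
$$2\sum_{s\in X}\#\{s\text{-edges with both ends in }Y_\tau\}\le\operatorname{dens}(X)\,|Y_\tau| .$$
Integrating over $\tau\in(0,\infty)$ gives
$$2\sum_{s\in X}W_s\le\operatorname{dens}(X)\binom{L+1}2 .$$
Divide by $\binom{L+1}2$ and let $L\to\infty$. ∎

For $d=1$, the pair $(1,z)$ is admissible exactly when $z>1/4$, and we recover the Belk–Brown bound.

### 2.3. The matrices

Fix $n\ge1$ and $\eta>0$, and put $D=n(n+1)$. For $0\le i\le n$, let
$$p_i=\frac1D\sum_{l=i}^nl=\frac12-\frac{i(i-1)}{2D},$$
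so that $0<p_i\le\frac12$. Define symmetric matrices indexed by $\{0,\dots,n\}$:
$$P(i,j)=\begin{cases}p_i,&i=j,\\ \max(i,j)/D,&i\ne j,\end{cases}\qquad
A(i,j)=\begin{cases}p_i(1-p_i),&i=j,\\ \eta,&i\ne j.\end{cases}$$
Row $i$ of $P$ has sum $i^2/D+p_i+(p_i-i/D)=1$, so $P$ is stochastic. If $j<i$, then $\sum_{l\ge i}P(l,j)=p_i$, and hence
$$\sum_{l<i}P(l,j)=1-p_i\qquad(j<i). \tag{2}$$

**Lemma 5.** *This pair $(P,A)$ is admissible.*

*Proof.* The limit $B=\lim B_r$ is symmetric and nonnegative, and satisfies $B=\min(P,A+B^2)$.

Suppose that $b=B(i,i)<p_i$ for some $i$. Then $b\ge p_i(1-p_i)+b^2$. This is impossible, since $u(1-u)$ is strictly increasing on $[0,\frac12]$. So $B$ and $P$ have the same diagonal.

We now show by induction on $i$ that they agree on $\{0,\dots,i\}^2$. The case $i=0$ is done. Let $i\ge1$, and choose $j<i$ for which $b=B(i,j)$ is least. If $b<i/D=P(i,j)$, then the induction hypothesis and (2) give
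$$b=\eta+\sum_lB(i,l)B(l,j)\ \ge\ \eta+p_ib+b\sum_{l<i}P(l,j)=\eta+b,$$
a contradiction. Thus $B(i,l)=i/D$ for all $l<i$, and symmetry completes the induction. ∎

For these matrices,
$$\langle A\rangle=n\eta+\frac14-\frac1{4(n+1)}\sum_{i=0}^n\left(\frac{i(i-1)}{n(n+1)}\right)^2 .$$
Take $\eta=n^{-2}$ and let $n\to\infty$. Then
$$\langle A\rangle\longrightarrow\frac14-\frac14\int_0^1u^4\,du=\frac15 .$$
Proposition 4 now proves Theorem 1. ∎

Already $n=2$ and $\eta\to0$ give $\langle A\rangle\to13/54$, and hence density at least $95/27=3.518\ldots$.

## 3. Group elements as weighted paths

Let $S(t)=\sum_ns_nt^n$. Following the idea of [4], we read a diagram from left to right while keeping two counters. We use Guba's length formula, which gives a simple transition rule.

### 3.1. The length formula

Each $g\in F$ has a unique normal form [3]
$$g=x_0^{a_0}x_1^{a_1}x_2^{a_2}\cdots x_2^{-b_2}x_1^{-b_1}x_0^{-b_0}.$$
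Here $(a_i)$ and $(b_i)$ are finitely supported sequences in $\mathbb N$, subject only to
$$a_ib_i>0\ \Longrightarrow\ a_{i+1}+b_{i+1}>0\qquad(i\ge0). \tag{3}$$

The canonical diagram of $g$ [5, §3] has vertices $0,1,2,\dots$ on a horizontal path, which we extend infinitely to the right. Each cell is a triangle with a left, a middle and a right vertex. We call the edge joining its left and right vertices its *arc*. The cells above the path are the carets of a binary forest whose leaves are the edges $[i,i+1]$, and the same holds for the cells below. Exactly $a_i$ upper cells and $b_i$ lower cells have left vertex $i$.

A vertex $i$ is *active* if it is the left vertex of a cell, or if $[i,i+1]$ lies on no cell and there is a cell to its right. An active vertex is *special* if its distance from $0$ in the diagram is greater than $1$. Guba's formula [5, Theorem 4] is
$$|g|=\sum_{i\ge0}(a_i+b_i)+2\,\#\{\text{special vertices}\}. \tag{4}$$

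### 3.2. The transition system

For $z=(h,k)\in\mathbb N^2$, write $z^-=((h-1)^+,(k-1)^+)$.

- A *position* is a pair $(z,e)$ with $e\in\{0,1\}$, where $e=1$ is allowed only if $h,k\ge1$. The *origin* is the position $o=((0,0),0)$.
- A *phase* is a pair $\sigma=\alpha\beta\in\{11,10,01,00\}$.
- A *state* is a position together with a phase. We write $o_\sigma$ for the origin in phase $\sigma$.

For a state, put
$$r=\alpha[h=0]+\beta[k=0].$$
A *transition* from this state consists of the following choices.

1. Choose $(a,b)\in\mathbb N^2$, with $(a,b)\ne(0,0)$ if $e=1$. The new position is $(z^-+(a,b),[ab>0])$.
2. If $\alpha=1$ and $h=0$, either keep $\alpha$ or change it to $0$. If $\beta=1$ and $k=0$, either keep $\beta$ or change it to $0$. No other change of phase is allowed.

The *cost* of the transition is $a+b+c$, where $c$ is computed from the old state:
$$c=\begin{cases}r,&r>0,\\ 2,&r=0,\text{ and either }a+b>0\text{ or }z=0,\\ 0,&\text{otherwise.}\end{cases}$$
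The cost of a path is the sum of the costs of its transitions. Let $Z(t)$ be the sum of $t^{\mathrm{cost}}$ over all finite paths from $o_{11}$ to $o_{00}$.

**Lemma 6.** $\displaystyle Z(t)=\frac{t^2}{(1-t^2)^2}\,S(t)$.

*Proof.* Each of $o_{11}$ and $o_{00}$ has exactly one transition to itself. It has $a=b=0$ and cost $2$, and we call it the *idle loop*. Call a path from $o_{11}$ to $o_{00}$ *trimmed* if it neither begins nor ends with an idle loop. Every path from $o_{11}$ to $o_{00}$ is obtained uniquely by adding idle loops at the two ends of a trimmed path. So it suffices to give a bijection from $F$ to the trimmed paths that sends $g$ to a path of cost $|g|+2$.

*The counters.* Given $g$, consider the upper cells with left vertex at least $1$. They form a forest on the edges $[i,i+1]$ with $i\ge1$. For $i\ge1$, let $h_i$ count those of these cells whose left vertex is less than $i$ and whose middle vertex is at least $i$.

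If $i=1$, or if $i$ separates two trees of this forest, then $h_i=0$. Otherwise $i$ is the middle vertex of exactly one of these cells, and $h_i>0$. Define $k_i$ in the same way from the lower cells. Then $z_i=(h_i,k_i)$ satisfies
$$z_1=0,\qquad z_{i+1}=z_i^-+(a_i,b_i).$$
Put $e_1=0$ and $e_{i+1}=[a_ib_i>0]$ for $i\ge1$.

*The phases.* The upper cells with left vertex $0$ successively attach the first $a_0$ trees of this forest to the edge $[0,1]$. Their arcs therefore end at the first $a_0$ indices $i\ge2$ with $h_i=0$.

Put $\alpha_1=1$. For $i\ge2$, put $\alpha_i=1$ if one of these arcs ends at a vertex $\ge i$, and $\alpha_i=0$ otherwise. Define $\beta_i$ in the same way from the lower cells. For $i\ge2$, the number of arcs joining $0$ to $i$ is then
$$r_i=\alpha_i[h_i=0]+\beta_i[k_i=0].$$
Moreover,
$$a_0=\sum_{i\ge2}\alpha_i[h_i=0],\qquad b_0=\sum_{i\ge2}\beta_i[k_i=0]. \tag{5}$$

*The bijection.* By (3) for $i\ge1$, the states $((z_i,e_i),\alpha_i\beta_i)$ form a path starting at $o_{11}$. Let $N$ be the least index from which all the states equal $o_{00}$, and stop the path at index $N$.

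The first transition is the idle loop exactly when $a_0b_0>0$ and $a_1=b_1=0$, that is, exactly when (3) fails for $i=0$. The last transition is not an idle loop, by the choice of $N$. So the path is trimmed.

Conversely, a trimmed path determines $a_i,b_i$ for $i\ge1$, taking them to be zero after its end. It determines $a_0,b_0$ by (5). These sequences satisfy (3), and the two constructions are mutually inverse.

*The cost.* Let $c_i$ be the value of $c$ for the $i$th transition, where $1\le i<N$. We have $c_1=2$. By (5), the indices $i\ge2$ with $r_i>0$ contribute $a_0+b_0$ to $\sum c_i$. These vertices are not special, and neither are $0$ and $1$.

Now let $i\ge2$ and $r_i=0$. Then $i$ is special if and only if it is active. There are three cases.

- If $a_i+b_i>0$, then $i$ is active, $i<N$, and $c_i=2$.
- If $a_i+b_i=0$ and $z_i\ne0$, then $[i,i+1]$ lies on a cell. So $i$ is not active, and $c_i=0$.
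- If $a_i+b_i=0$ and $z_i=0$, then the state is $o_{00}$, and $[i,i+1]$ lies on no cell. There is a cell to its right exactly when $i<N$, and in that case $c_i=2$.

By (4), the total cost is $|g|+2$. ∎

### 3.3. Excursions

An *excursion* is a path with at least one transition whose first and last positions are $o$ and whose other positions are not $o$. Let $E_{\sigma,\sigma'}(t)$ be the sum of $t^{\mathrm{cost}}$ over the excursions from $o_\sigma$ to $o_{\sigma'}$. Every transition from the origin has positive cost, so these series have no constant term.

Exchanging the two coordinates is a symmetry of the system. Put $E=E_{10,10}=E_{01,01}$. Since $\alpha$ and $\beta$ never increase, a path visits at most one of the phases $10$ and $01$. Decomposing paths into excursions gives
$$Z=\frac1{(1-E_{11,11})(1-E_{00,00})}\left(E_{11,00}+\frac{2E_{11,10}E_{10,00}}{1-E}\right). \tag{6}$$

## 4. Proof of Theorem 2

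Put
$$\rho=\frac{3-\sqrt5}2=0.3819\ldots,\qquad t_0=\frac5{13}=0.3846\ldots.$$
We use a superharmonic function to show that all the excursion series converge at $t_0$, with $E_{11,11}(t_0)<1$ and $E_{00,00}(t_0)<1$. We then use a harmonic function to show that $E(\rho)=1$.

### 4.1. The transfer operators

Fix $0<t<1$ and put $q=1-t^2$. For a phase $\sigma$ and a function $\psi$ on positions, define
$$(\mathcal L_\sigma\psi)(z,e)=\sum_{(a,b)}t^{a+b+c}\,\psi\big(z^-+(a,b),[ab>0]\big).$$
The sum is over the pairs allowed at $(z,e)$, and $c$ is computed in phase $\sigma$.

For $f:\mathbb N^2\to[0,\infty)$ with $\sum_{a,b}t^{a+b}f(a,b)<\infty$, define
$$\hat f(z,e)=f(z)-e\,f(z^-),\qquad Jf(z)=q\sum_{a,b\ge0}t^{a+b}f(z+(a,b)).$$

**Lemma 7.** *We have $\mathcal L_\sigma\hat f(z,e)=K_\sigma f(z)-e\,f(z^-)$, where*
$$K_\sigma f(z)=\begin{cases}t\,Jf(z^-),&r=1,\\ t^2Jf(0),&z=0\text{ and }\sigma\in\{00,11\},\\ q\,f(z^-)+t^2Jf(z^-),&r=0\text{ and }z\ne0.\end{cases}$$
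*These three cases are disjoint and exhaustive.*

*Proof.* The last assertion follows from the definition of $r$. Next,
$$\sum_{a,b\ge0}t^{a+b}\hat f\big(z^-+(a,b),[ab>0]\big)=Jf(z^-),$$
because the subtracted terms add up to
$$\sum_{a,b\ge1}t^{a+b}f\big(z^-+(a-1,b-1)\big)=t^2\sum_{a,b\ge0}t^{a+b}f\big(z^-+(a,b)\big).$$

In the first two cases $e=0$, and $c$ is constantly $1$ or constantly $2$, respectively. This gives the formula.

In the third case, the nonzero pairs $(a,b)$ contribute $t^2\big(Jf(z^-)-f(z^-)\big)$. The zero pair contributes $(1-e)f(z^-)$. ∎

### 4.2. A superharmonic function at $t_0$

Let $\mu=17/20$ and $\nu=2\mu=17/10$. Define
$$v(h,k)=\mu^h\nu^k+\nu^h\mu^k,\qquad f(z)=\begin{cases}v(z),&z\ne0,\\1,&z=0.\end{cases}$$
From now on $f$ denotes this function. Note that $f(0)=v(0)-1$ and $\hat f(o)=1$.

If $h,k\ge1$, then $f(z^-)\le v(z^-)=f(z)/(\mu\nu)$, where $\mu\nu=289/200$. So at every position,
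$$\hat f(z,e)\ge\tfrac{89}{289}f(z)\ge\tfrac14f(z)>0. \tag{7}$$

**Lemma 8.** *Let $t=t_0$ and $\kappa=1536/1547<1$. Then $\mathcal L_\sigma\hat f\le\kappa\hat f$ at every position and in every phase, except possibly at the origin in phases $10$ and $01$. In every phase, $\mathcal L_\sigma\hat f(o)\le5/2$.*

*Proof.* By Lemma 7, and since $\kappa<1$, the inequality $K_\sigma f(z)\le\kappa f(z)$ implies $\mathcal L_\sigma\hat f(z,e)\le\kappa\hat f(z,e)$. So it suffices to estimate $K_\sigma f$.

We have $q=144/169$ and $t\nu=17/26<1$. Summing geometric series gives $Jv=\gamma v$, where
$$\gamma=\frac q{(1-t\mu)(1-t\nu)}=\frac{144/169}{(35/52)(9/26)}=\frac{128}{35}.$$
Hence
$$q+t^2\gamma=\frac{1648}{1183}<\frac{1664}{1183}=\frac{128}{91}=t\gamma .$$

*Case $z^-\ne0$.* Here $f=v$ on $z^-+\mathbb N^2$, so
$$K_\sigma f(z)\le\tfrac{128}{91}\,v(z^-).$$
If $h,k\ge1$, then $v(z)/v(z^-)=289/200>17/12$. Otherwise $z$ is $(l,0)$ or $(0,l)$ with $l\ge2$, and
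$$\frac{v(z)}{v(z^-)}=\mu\,\frac{1+2^l}{1+2^{l-1}}\ge\frac53\,\mu=\frac{17}{12}.$$
Thus $K_\sigma f(z)\le\frac{128}{91}\cdot\frac{12}{17}f(z)=\kappa f(z)$.

*Case $z^-=0$.* Here
$$Jf(0)=2\gamma-q=\frac{256}{35}-\frac{144}{169}<\frac{13}2 .$$
The three expressions in Lemma 7 are therefore less than $5/2$, $25/26$ and $2$, respectively. This proves the last assertion of the lemma.

If $z\in\{(1,0),(0,1),(1,1)\}$, then $f(z)\ge51/20$, so $\kappa f(z)>5/2$. If $z=0$ and $\sigma\in\{00,11\}$, then $K_\sigma f(0)<25/26<\kappa=\kappa f(0)$. ∎

Fix $n\ge1$ and a sequence of $n+1$ phases. Consider the paths with $n$ transitions and this phase sequence that start at position $o$ and have no intermediate position equal to $o$. Such a path is determined by its pairs $(a,b)$, and the restrictions on phase changes only remove possibilities. Applying Lemma 8 to the transitions, from the last to the first, gives
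$$\sum_{\text{such paths}}t_0^{\mathrm{cost}}\,\hat f(\text{final position})\le\tfrac52\,\kappa^{n-1}. \tag{8}$$

**Corollary 9.** *Every $E_{\sigma,\sigma'}(t_0)$ is finite. Moreover, $E_{11,11}(t_0)<1$ and $E_{00,00}(t_0)<1$.*

*Proof.* Each of $\alpha,\beta$ changes at most once. So paths with $n$ transitions from a given state have at most $(n+1)^2$ possible phase sequences. By (8),
$$E_{\sigma,\sigma'}(t_0)\le\frac52\sum_{n\ge1}(n+1)^2\kappa^{n-1}<\infty .$$

For $\sigma\in\{00,11\}$, sum over all paths from $o_\sigma$ to itself. Such paths stay in phase $\sigma$, so Lemma 8 gives
$$\sum_{m\ge0}E_{\sigma,\sigma}(t_0)^m\le\sum_{n\ge0}(\mathcal L_\sigma^n\hat f)(o)\le\sum_{n\ge0}\kappa^n<\infty .$$
Hence $E_{\sigma,\sigma}(t_0)<1$. ∎

### 4.3. A harmonic function at $\rho$

**Lemma 10.** $E(\rho)=1$.

*Proof.* Take $t=\rho$, so that $q=1-\rho^2$ and $(1-\rho)^2=\rho$. Put
$$\xi=q+\rho=\sqrt5-1,\qquad u(h,k)=\xi^h .$$
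Since $1-\rho\xi=(1-\rho)q>0$, we have
$$Ju=\frac q{(1-\rho\xi)(1-\rho)}\,u=\frac u{(1-\rho)^2}=\frac u\rho .$$

In phase $10$ we have $r=[h=0]$. If $h=0$, then
$$K_{10}u(z)=\rho\,Ju(z^-)=1=u(z).$$
If $h\ge1$, then
$$K_{10}u(z)=(q+\rho)\,\xi^{h-1}=u(z).$$
By Lemma 7, therefore,
$$\mathcal L_{10}\hat u=\hat u. \tag{9}$$

Next we compare $u$ with $f$. If $k\le h$, then $\nu^h\mu^k\ge(\mu\nu)^h$. If $k\ge h$, then $\mu^h\nu^k\ge(\mu\nu)^h$. Since $1<\xi<\mu\nu$ and $u(0)=f(0)$, it follows that $u\le f$. Together with (7), this gives
$$0\le\hat u\le4\hat f. \tag{10}$$

Iterate (9) $n$ times starting from $o$, stopping each path at its first return to $o$. We obtain
$$1=\hat u(o)=\sum_{\substack{\text{excursions }o_{10}\to o_{10}\\ \text{with at most }n\text{ transitions}}}\rho^{\mathrm{cost}}+R_n .$$
Here $R_n$ is the sum of $\rho^{\mathrm{cost}}\,\hat u(\text{final position})$ over the paths in phase $10$ with $n$ transitions that start at $o$ and do not return to it.

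Costs are nonnegative and $\rho<t_0$, so (8) and (10) give $0\le R_n\le10\kappa^{n-1}$. Let $n\to\infty$. ∎

### 4.4. Conclusion

By Corollary 9, all the excursion series are holomorphic in the disc $|t|<t_0$. Their coefficients are nonnegative, so $1-E_{11,11}$ and $1-E_{00,00}$ have no zeros in this disc. Every transition from $o_{11}$ costs at least $2$, so $E_{11,00}$ and $E_{11,10}$ are divisible by $t^2$.

Lemma 6 and (6) therefore give
$$S(t)=H_0(t)+\frac{H_1(t)}{1-E(t)},$$
where $H_0$ and $H_1$ are holomorphic in $|t|<t_0$, and
$$H_1=\frac{2(1-t^2)^2\,E_{11,10}\,E_{10,00}}{t^2(1-E_{11,11})(1-E_{00,00})}.$$
There are transitions $o_{11}\to o_{10}$ and $o_{10}\to o_{00}$, so $H_1(\rho)>0$.

The series $E$ has nonnegative coefficients. Its coefficient of $t$ is positive, because the transition from $o_{10}$ to itself costs $1$. Hence, for $|t|\le\rho$ with $t\ne\rho$,
$$\operatorname{Re}E(t)<E(\rho)=1.$$
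Also $E'(\rho)>0$. So $\rho$ is a simple zero of $1-E$, and it is the only zero in $|t|\le\rho$.

Consequently there is $t_1\in(\rho,t_0)$ such that
$$S(t)-\frac C{1-t/\rho},\qquad\text{where } C=\frac{H_1(\rho)}{\rho E'(\rho)}>0,$$
extends holomorphically to a neighbourhood of the disc $|t|\le t_1$. Cauchy's estimate gives
$$s_n=C\rho^{-n}+O(t_1^{-n}).$$
Since $\rho^{-1}=(3+\sqrt5)/2$, this proves Theorem 2 with $\lambda=1/t_1$. ∎
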